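\documentclass{article}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SV}{\mathfrak{S}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title{Discrete chains and the systolic volume of lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in each fixed dimension $2n+1\geq 3$ the systolic volume of a lens space is $(\log m)^{1+o(1)}$, where $m$ is the order of the fundamental group. The growth in $m$ was left open by Babenko, Balacheff and Bulteau, whose upper bound has order $m^{n}$. The theorem follows from a combinatorial one: every homology class of the cyclic group of order $m$ is carried by a cycle with at most $(\log m)^{1+o(1)}$ simplices. We build these cycles by refining discrete chains and moving them onto a finite net, steps that resemble those of Plaut and Wilkins for the fundamental group. Fast polynomial multiplication allows us to refine in several directions at nearly the cost of one.
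\end{abstract}

\section{Introduction}

In \cite{G1}, Gromov proved that the \textit{systolic volume}
\[
\SV(M):=\inf_{g}\frac{\mathrm{vol}(M,g)}{\mathrm{sys}(M,g)^{d}}
\]
of a closed essential $d$-manifold is positive. Here the infimum is over Riemannian metrics and $\mathrm{sys}$ is the length of a shortest non-contractible loop. He also began to study how $\SV(M)$ grows with the topological complexity of $M$ (\cite{G1}, \cite{G2}). Lens spaces are a basic test case. They have zero simplicial volume and the rational homology of a sphere, so only torsion can make their systolic volume large. Babenko, Balacheff and Bulteau \cite{BBB} proved that a lens space $L$ of dimension $2n+1$ with fundamental group $\Z_{m}$ satisfies
\begin{equation}
c_{n}(\log m)^{1-c_{n}^{\prime }/\sqrt{\log \log m}}\leq \SV(L)\leq C_{n}\,m^{n}.  \label{old}
\end{equation}
These bounds are exponentially far apart, and the asymptotic behavior of $\SV(L)$ is posed in \cite{BBB} as an open question.

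In this paper we show that the lower bound has the correct exponent, in every dimension and for every lens space.

\begin{theorem}
\label{lens}For every $n\geq 1$ and $\varepsilon >0$ there are constants $c,C>0$ such that every lens space $L$ of dimension $2n+1$ with fundamental group of order $m\geq 2$ satisfies
\[
c(\log m)^{1-\varepsilon }\leq \SV(L)\leq C(\log m)^{1+\varepsilon }.
\]
\end{theorem}

The lower bound is contained in (\ref{old}); our contribution is the upper bound. It holds for a larger class of manifolds.

\begin{corollary}
\label{sylow}Let $M$ be a closed, orientable, essential manifold of dimension $2n+1\geq 3$ whose fundamental group $\Gamma $ is finite and has cyclic Sylow subgroups. Then $\SV(M)\leq C(\log |\Gamma |)^{1+\varepsilon }$, where $C$ depends only on $n$ and $\varepsilon >0$. This applies to all non-simply connected spherical space forms of dimension $4j+1\geq 5$.
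\end{corollary}

Parts of our method resemble the discrete homotopy theory of Berestovskii and Plaut \cite{BP}, in the form given to it by Plaut and Wilkins \cite{PW}. There a path is replaced by a finite chain of points, and a homotopy by \textit{basic moves} that insert or delete one point. Two operations do most of the work: refining a chain by midpoints, and moving it to a nearby chain in a finite net. They reduce the fundamental group of a space, at a given scale, to the edge group of a finite complex called a \textit{chassis}, whose relators have the form $g_{i}g_{j}=g_{k}$. We use similar operations in higher dimensions and for the opposite purpose. We first build a small finite complex and then read off a metric from it.

For a group $\Gamma $, let $C_{d}(\Gamma )$ be the free abelian group on the chains $\{x_{0},\dots ,x_{d}\}$ in $\Gamma $, taken up to translation, where a chain with two equal consecutive points is set to zero. The boundary of a chain is the alternating sum of the chains obtained by deleting one point. This is the normalized bar complex, and it computes the integral homology $H_{\ast }(\Gamma )$. We denote a chain by its sequence of steps $[a_{1}|\cdots |a_{d}]$, so the chains with $d=2$ are the relators above. The \textit{size} $|z|$ of an element is the sum of the absolute values of its coefficients. Our geometric results are consequences of the next theorem.

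\begin{theorem}
\label{main}For every $n\geq 1$ and $\varepsilon >0$ there is a constant $C$ such that, for all $m\geq 2$, every class in $H_{2n+1}(\Z_{m})$ is represented by a cycle $z\in C_{2n+1}(\Z_{m})$ with $|z|\leq C(\log m)^{1+\varepsilon }$.
\end{theorem}

A special case shows what is involved. Let $m=2^{k}$ and let $g$ generate $\Z_{m}$. Inserting a midpoint in a step is recorded by $\partial [a|a]=2[a]-[2a]$. After $k$ midpoint refinements we obtain
\[
y=\sum_{j=0}^{k-1}2^{k-1-j}\,[2^{j}g\,|\,2^{j}g],\qquad \partial y=m[g].
\]
This doubling underlies the logarithmic presentations of $\Z_{m}$ in \cite{PP} and \cite{BBB}. The product $[g]\,y^{n}$ is a cycle representing $n!$ times a generator of $H_{2n+1}(\Z_{m})\cong \Z_{m}$. Its coefficients are enormous, but they can be absorbed into the first factor by trading $j[g]$ for $[jg]$. The serious difficulty is that $y^{n}$ has about $k^{n}$ terms.

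The coefficient of a term of $y^{n}$ is governed by the sum $j_{1}+\cdots +j_{n}$ of its indices. Thus $y^{n}$ has the pattern of the schoolbook product of $n$ polynomials of degree $k$. Such a product can be computed with $k^{1+o(1)}$ multiplications by the recursive method of Toom \cite{To}, and in the third section we carry out this recursion on cycles. Regrouping terms leaves errors along their faces, but the errors involve fewer directions of refinement and turn out to be harmless (Proposition \ref{fast}). In the fourth section we reach an arbitrary $m$ by moving the result onto a net of $m$ points in the circle. This gives all multiples of a fixed integer in $H_{2n+1}(\Z_{m})$, and a separate argument handles the primes dividing that integer.

We do not determine the factor $(\log m)^{o(1)}$, nor the dependence of the constants on $n$, about which \cite{BBB} also asks. Is $\SV(L)$ always within a power of $\log \log m$ of $\log m$?

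\section{Basic Filling Tools}

We fix $n\geq 1$ and $\varepsilon >0$. A quantity is \textit{bounded} if it is at most a constant depending only on $n$ and $\varepsilon $. A \textit{based complex} is a non-negatively graded complex of free abelian groups with a chosen basis, so that the size $|z|$ is defined. Tensor products have the product basis and the usual signs. The \textit{norm} of a homomorphism $f$ is the supremum of $|f(\sigma )|$ over basis elements $\sigma $ of degree at most $2n+2$. We call $f$ bounded if its norm is bounded.

For an abelian group $A$, the shuffle product makes $C(A)$ a graded commutative differential ring (\cite{Br}, V.5), and this product is bounded. To absorb coefficients we need a complex that depends additively on $A$ up to homotopy, which $C(A)$ does not. We use the Breen--Deligne resolution, with its grading shifted by one.

\begin{theorem}[Breen--Deligne; see \protect\cite{Sch}, Theorem 4.5]
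\label{bd}There is a functor $P$ from abelian groups to chain complexes with the following properties.

\begin{enumerate}
\item $P_{j}(A)=0$ for $j\leq 0$, and $P_{1}(A)=\Z[A]$ is free on symbols $\gen{a}$, $a\in A$. Each $P_{j}$ is a finite direct sum of functors of the form $A\mapsto \Z[A^{r}]$.

\item The map $\pi \gen{a}=a$ induces an isomorphism $H_{1}(P(A))\cong A$, and $H_{j}(P(A))=0$ for $j\geq 2$.
\end{enumerate}
\end{theorem}

Thus $P(A)$ is a based complex. We regard $A$ as a complex concentrated in degree $1$, so that $\pi :P(A)\rightarrow A$ is a quasi-isomorphism. If $A$ is a $\Z[t]$-module and $u\in \Z[t]$, multiplication by $u$ induces a chain map $\mu _{u}$ of $P(A)$. These maps commute with one another and have norm $1$, however large $u$ may be. We will use this repeatedly.

The first lemma is an instance of the method of acyclic models.

\begin{lemma}
\label{models}Consider $P(A_{0})\otimes \cdots \otimes P(A_{l})$ as a functor of $\Z[t]$-modules $A_{0},\dots ,A_{l}$.

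\begin{enumerate}
\item Every natural endomorphism has finite norm, with a bound independent of the modules.

\item A natural chain map of degree $j\geq 0$ from this complex to itself is naturally null-homotopic if $j\geq 1$, or if $j=0$ and it induces zero on the lowest homology group $A_{0}\otimes \cdots \otimes A_{l}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each degree the functor is a finite sum of functors $\Z[A_{0}^{r_{0}}\times \cdots \times A_{l}^{r_{l}}]$. A natural map out of such a summand amounts to a choice of image for the tautological basis element, taken with $A_{i}=\Z[t]^{r_{i}}$. Every other basis element is the image of this one under module homomorphisms, which gives the first part. For these free modules, the K\"{u}nneth formula shows that the complex has no homology above its lowest degree. Hence a null-homotopy may be chosen on the tautological elements, one degree at a time.
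\end{proof}

In the same way the differential of $P(A)$ is bounded, independently of $A$. We call $z\in P_{j}(A)$ a \textit{reduced cycle} if $\partial z=0$ and, in the case $j=1$, $\pi (z)=0$. Short reduced cycles follow only finitely many patterns, and so they can be filled uniformly.

\begin{lemma}
\label{fill}For every $\ell $ there is an $\ell ^{\prime }$ such that, for every abelian group $A$, every reduced cycle $z\in P(A)$ of degree at most $2n+2$ with $|z|\leq \ell $ is the boundary of a chain of size at most $\ell ^{\prime }$.
\end{lemma}

\begin{proof}
Write $z$ as a sum of at most $\ell $ signed basis elements, each of which is a tuple of elements of $A$. By naturality, the differential is a fixed integer combination of maps given by integer matrices. So the fact that $z$ is a reduced cycle follows from certain equalities between integer linear forms in the entries of the tuples. These equalities come from a finite list depending only on $\ell $ and $n$. Let $A^{\prime }$ be the abelian group with one generator for each entry and these equalities as relations. Then $z$ is the image of a reduced cycle $z^{\prime }\in P(A^{\prime })$, which is a boundary by Theorem \ref{bd}. Only finitely many pairs $(A^{\prime },z^{\prime })$ occur.
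\end{proof}

The next lemma converts control of the number of terms into control of size.

\begin{lemma}
\label{absorb}Let $G$ be an abelian group and $E,E^{\prime }$ based complexes with bounded differentials. Let $f:G\otimes E\rightarrow G\otimes E^{\prime }$ be a chain map such that $f(x\otimes \sigma )$ involves a bounded number of basis elements of $E^{\prime }$ whenever $\sigma $ is a basis element and $x\otimes \sigma $ has degree at most $2n+2$. Then in these degrees there is a bounded chain map $F:P(G)\otimes E\rightarrow P(G)\otimes E^{\prime }$ with $(\pi \otimes 1)F=f(\pi \otimes 1)$.
\end{lemma}

\begin{proof}
We define $F$ by induction on the degree. For a basis element $\beta $, the chain $z:=F(\partial \beta )$ is a cycle of bounded size. The element $w:=f(\pi \otimes 1)\beta =\sum_{\tau }w_{\tau }\otimes \tau $ has a bounded number of terms, and $\partial w=(\pi \otimes 1)z$. Put $u:=\sum_{\tau }\gen{w_{\tau }}\otimes \tau $, the sum being over those terms. Then $z-\partial u$ is a cycle of bounded size in $(\ker \pi )\otimes E^{\prime }$.

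The part of this cycle of highest degree in $E^{\prime }$ has the form $\sum_{\tau }z_{\tau }\otimes \tau $, where the $z_{\tau }$ are reduced cycles. By Lemma \ref{fill}, $z_{\tau }=\partial v_{\tau }$ with $|v_{\tau }|$ bounded. Adding $\sum_{\tau }v_{\tau }\otimes \tau $ to $u$ does not change $(\pi \otimes 1)u$, and it lowers the highest $E^{\prime }$-degree that occurs in $z-\partial u$. After a bounded number of such steps $\partial u=z$, and we set $F(\beta ):=u$.
\end{proof}

We can pass from $P(A)$ to the bar complex at the price of a fixed multiple.

\begin{lemma}
\label{psi}There is an integer $D\geq 1$, depending only on $n$, and a natural chain map $\psi :P(A)\rightarrow C(A)$, defined in degrees at most $2n+2$, such that $\psi \gen{a}=D[a]$. It is bounded.
\end{lemma}

\begin{proof}
As in Lemma \ref{models}, it suffices to work with finitely generated free abelian groups $A$, and boundedness follows from naturality. For such groups $H_{j}(A)=\Lambda ^{j}A$. Start with $\psi _{1}\gen{a}=[a]$. Since $\pi \partial =0$, the map $\psi _{1}\partial $ takes values in the boundaries, so we may choose $\psi _{2}$.

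Suppose $\psi _{1},\dots ,\psi _{j}$ have been constructed, with $j\geq 2$. The obstruction to continuing is the natural map $o:P_{j+1}(A)\rightarrow \Lambda ^{j}A$ that sends $\sigma $ to the class of $\psi _{j}\partial \sigma $. We have $o\partial =0$, and $o\mu _{2}=2^{j}o$ by naturality. Lemma \ref{models} gives a natural $h$ with $\mu _{2}-2=\partial h+h\partial $. Therefore
\[
(2^{j}-2)\,o=oh\partial .
\]
Lift $oh$ to a natural map $\eta $ from $P_{j}(A)$ to the cycles of $C_{j}(A)$. Multiply $\psi _{1},\dots ,\psi _{j}$ by $2^{j}-2$ and then subtract $\eta $ from the last of them. The result is still a chain map, and its obstruction is zero.
\end{proof}

We recall some standard facts about a cyclic group $G$ of order $m\geq 2$ with generator $g$ (see \cite{Br}). For $j\geq 1$ we have $H_{2j-1}(G)\cong \Z_{m}$ and $H_{2j}(G)=0$. The Bockstein map $H_{2j}(G;\Z_{m})\rightarrow H_{2j-1}(G)$ is an isomorphism. Let $\chi \in H^{2}(G;\Z)$ be the Chern class of a faithful character. Then $\chi ^{j}$ generates $H^{2j}(G;\Z)$, and evaluation of $\chi ^{j}$ is an isomorphism $H_{2j}(G;\Z_{m})\rightarrow \Z_{m}$. Finally, the addition map $G^{j}\rightarrow G$ pulls $\chi $ back to the sum $\chi _{1}+\cdots +\chi _{j}$ of the classes of the factors.

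\begin{lemma}
\label{class}Suppose $e\in P_{2}(G)$ and $\partial e=m\gen{g}$. For $1\leq j\leq n+1$, the chain $j\,\psi \gen{g}\,\psi (e)^{j-1}$ is a cycle representing $j!\,D^{j}$ times a generator of $H_{2j-1}(G)$.
\end{lemma}

\begin{proof}
This chain is $\frac{1}{m}\partial (\psi (e)^{j})$, so it represents the Bockstein of the mod $m$ cycle $\psi (e)^{j}$. The Bockstein of $\psi (e)$ is $D[g]$, hence $\chi (\psi (e))$ is $D$ times a unit of $\Z_{m}$. The value of $\chi ^{j}$ on $\psi (e)^{j}$ is the value of $(\chi _{1}+\cdots +\chi _{j})^{j}$ on $\psi (e)\times \cdots \times \psi (e)$, which is $j!\,\chi (\psi (e))^{j}$.
\end{proof}

\section{Fast Refinement}

We begin with the fact about polynomial multiplication that drives the construction. It has to hold over $\Z$, so we use cyclotomic moduli in place of evaluation points. This is a familiar device in arithmetic complexity (compare \cite{Wi}, \cite{CK}), and we include a proof.

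Let $v_{0},\dots ,v_{b-1}$ be a basis of $\Z^{b}$, and let $R(b)$ be the least number of pure tensors whose sum is
\[
S_{b}:=\sum_{0\leq a_{1},\dots ,a_{n}<b}t^{a_{1}+\cdots +a_{n}}\otimes v_{a_{1}}\otimes \cdots \otimes v_{a_{n}}\ \in \ \Z[t]\otimes (\Z^{b})^{\otimes n}.
\]

\begin{lemma}
\label{rank}There is an integer $b\geq 2$ with $R(b)\leq b^{1+\varepsilon }$.
\end{lemma}

\begin{proof}
The function $R$ is non-decreasing. For primes $p$, the monic polynomials $Q_{p}=1+t+\cdots +t^{p-1}$ are pairwise comaximal in $\Z[t]$, as one sees by running the Euclidean algorithm on the exponents. Let $\nu $ be the number of primes $p\leq L$, and put $b:=\lfloor L\nu /3n\rfloor $. By the prime number theorem, for large $L$ we have $b\geq L^{3/2}$ and
\[
d:=\sum_{p\leq L}(p-1)>n(b-1).
\]
By the Chinese remainder theorem, the group of polynomials of degree less than $d$ maps isomorphically onto $\bigoplus_{p\leq L}\Z[t]/(Q_{p})$. All powers of $t$ in $S_{b}$ belong to this group. Modulo $Q_{p}$ we have $t^{p}=1$, so $S_{b}$ becomes the image of $S_{p}$ under the substitution $v_{a}\mapsto \sum_{a^{\prime }\equiv a\ (p)}v_{a^{\prime }}$. Hence $R(b)\leq \nu R(L)$, and for large $L$,
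\[
R(b)/b\leq 4n\,R(L)/L.
\]
Iterating $L\mapsto b$ produces a sequence $b_{i}$ with $R(b_{i})/b_{i}=O((4n)^{i})$ and $\log b_{i}\geq (3/2)^{i}$. Any sufficiently late term will do.
\end{proof}

Fix such a $b$. For $\Z[t]$-modules $A_{0},\dots ,A_{n}$ let
\[
T:=P(A_{0})\otimes \cdots \otimes P(A_{n}).
\]
We call the factors \textit{slots} and write $\mu _{u}^{(i)}$ for $\mu _{u}$ acting in slot $i$. An operator \textit{acts in the slots} $J$ if it is the tensor product of a natural operator on those slots with the identity on the others.

Refining a step in slot $i$ into $u$ equal steps, and absorbing the coefficient $u$ in slot $0$, is a homotopy from $\mu _{u}^{(i)}$ to $\mu _{u}^{(0)}$. The following Koszul complex adjoins these homotopies, and all their products, as single cells.

\begin{definition}
For $u\in \Z[t]$, let $K(u):=\Lambda (\theta _{1},\dots ,\theta _{n})\otimes T$, where each $\theta _{i}$ has degree $1$. It is the direct sum of the based groups $\theta _{I}T$, $I\subset \{1,\dots ,n\}$. Its differential is $\partial +\delta _{u}$, where for $I=\{i_{1}<\cdots <i_{l}\}$ and $w\in T$,
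\[
\partial (\theta _{I}w)=(-1)^{l}\theta _{I}\partial w,\qquad \delta _{u}(\theta _{I}w)=\sum_{s=1}^{l}(-1)^{s-1}\theta _{I\setminus i_{s}}\bigl(\mu _{u}^{(i_{s})}-\mu _{u}^{(0)}\bigr)w.
\]
We identify $T$ with the subcomplex $\theta _{\emptyset }T$.
\end{definition}

The obvious way to express a refinement by $t^{b}$ through refinements by $t$ multiplies sizes on $\theta _{I}T$ by $b^{|I|}$. We can do better. The correction of a map one filtration step at a time, used in the next proof, goes back to Wall \cite{Wa}.

\begin{lemma}
\label{step}Let $f=\lambda t^{b}$, where $\lambda $ is a positive integer. There is a natural chain map $\Phi =\Phi _{0}+\cdots +\Phi _{n}:K(f)\rightarrow K(t)$ such that:

\begin{enumerate}
\item $\Phi _{j}$ maps $\theta _{I}T$ to the sum of the $\theta _{J}T$ with $J\subset I$ and $|J|=|I|-j$, by operators acting in the slots $\{0\}\cup I$.

\item $\Phi _{0}$ is the identity on $T$ and has norm at most $b^{1+\varepsilon }$.
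\end{enumerate}
\end{lemma}

\begin{proof}
Write $t_{i}$ for the action of $t$ on the $i^{th}$ factor of $A_{0}\otimes \cdots \otimes A_{n}$, and put
\[
\Delta _{i}:=\frac{f(t_{i})-f(t_{0})}{t_{i}-t_{0}}=\lambda \sum_{a=0}^{b-1}t_{0}^{a}t_{i}^{b-1-a},\qquad \Delta _{I}:=\prod_{i\in I}\Delta _{i}.
\]
The polynomial $\Delta _{I}$ is the image of $S_{b}$ under a tensor product of linear maps. Namely, send $t^{a}$ to $t_{0}^{a}$, send $v_{a}$ to $\lambda t_{i}^{b-1-a}$ in the factors $i\in I$, and take the coefficient of $v_{0}$ in the other factors. So for $I\neq \emptyset $ we may write
\[
\Delta _{I}=\sum_{s=1}^{R(b)}\ \prod_{i\in \{0\}\cup I}u_{s,i}(t_{i}),\qquad u_{s,i}\in \Z[t].
\]
Define $\Phi _{0}$ on $\theta _{I}T$ to be $\sum_{s}\prod_{i}\mu _{u_{s,i}}^{(i)}$, and on $T$ to be the identity. It commutes with $\partial $, has norm at most $R(b)$, and induces multiplication by $\Delta _{I}$ on the lowest homology group.

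The equations that make $\Phi $ a chain map are
\begin{equation}
\partial \Phi _{j}-\Phi _{j}\partial =O_{j},\qquad \text{where }O_{j}:=\Phi _{j-1}\delta _{f}-\delta _{t}\Phi _{j-1}.  \label{obs}
\end{equation}
Suppose they have been solved for indices less than $j$, and put $O_{0}=0$. Since each $\delta $ anticommutes with $\partial $ and has square zero,
\[
\partial O_{j}+O_{j}\partial =O_{j-1}\delta _{f}+\delta _{t}O_{j-1}=0.
\]
Thus, up to signs, each component $\theta _{I}T\rightarrow \theta _{J}T$ of $O_{j}$ is a natural chain map of $T$ of degree $j-1$, acting in the slots $\{0\}\cup I$. If $j=1$ and $J=I\setminus i$, then on the lowest homology group it induces multiplication by
\[
\pm \bigl(\Delta _{I\setminus i}\,(f(t_{i})-f(t_{0}))-(t_{i}-t_{0})\,\Delta _{I}\bigr)=0.
\]
So for every $j\geq 1$, Lemma \ref{models}, applied to the slots $\{0\}\cup I$, gives a natural null-homotopy of each component. These null-homotopies define a solution $\Phi _{j}$ of (\ref{obs}). For $j>n$ the equation is vacuous.
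\end{proof}

We have no useful estimate for the norms of $\Phi _{1},\dots ,\Phi _{n}$. None is needed, because in a long composition they can occur at most $n$ times.

\begin{proposition}
\label{fast}Let $p$ be a prime, $B=p^{k}$ with $k\geq 0$, and let $A_{0},\dots ,A_{n}$ be abelian groups. There is a natural chain map $r:K(B)\rightarrow T$ that is the identity on $T$ and is given on $\theta _{I}T$ by an operator $r_{I}$ acting in the slots $\{0\}\cup I$. Its norm is at most $C(k+1)^{1+2\varepsilon }$, where $C$ depends only on $n$, $\varepsilon $ and $p$.
\end{proposition}

\begin{proof}
Let $d_{1},\dots ,d_{s}$ be the digits of $k$ in base $b$, the most significant first, so that $b^{s}\leq b(k+1)$. Put $B_{0}=1$ and $B_{j}=p^{d_{j}}B_{j-1}^{b}$. Then $B_{s}=B$. Letting $t$ act as multiplication by $B_{j-1}$ and taking $\lambda =p^{d_{j}}$ in Lemma \ref{step}, we obtain a chain map $K(B_{j})\rightarrow K(B_{j-1})$. Since $\delta _{1}=0$, the projection $K(1)\rightarrow T$ is also a chain map. Let $r$ be the composition
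\[
K(B_{s})\rightarrow K(B_{s-1})\rightarrow \cdots \rightarrow K(1)\rightarrow T.
\]
Only the norm remains to be checked. There are at most $b$ values of $\lambda $, so by Lemma \ref{models} there is a $\kappa =\kappa (n,\varepsilon ,p)\geq 1$ bounding the norm of $\Phi -\Phi _{0}$ at every step. Expand the composition, writing each factor as $\Phi _{0}+(\Phi -\Phi _{0})$. Since $\Phi -\Phi _{0}$ lowers $|I|$, a term in which it occurs more than $n$ times is zero. The norm of $r$ is therefore at most
\[
\sum_{j=0}^{n}\binom{s}{j}\kappa ^{j}\,b^{(1+\varepsilon )s}\leq C(k+1)^{1+2\varepsilon }.
\]
\end{proof}

\section{Nets and Small Primes}

In this section $G=\Z_{m}$ has generator $g$, and
\[
N:=(n+1)!\,D^{n+1},
\]
with $D$ as in Lemma \ref{psi}. Applying $\psi $ in each slot and multiplying gives a bounded chain map
\[
\Psi :P(G)^{\otimes (n+1)}\rightarrow C(G)
\]
in degrees at most $2n+2$. We call a chain \textit{short} if its size is at most a bounded multiple of $(\log m)^{1+2\varepsilon }$.

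Let $B>m$. We think of $a\in \Z$ as the point $a/B$ of the circle $\mathbb{R}/\Z$, and move it to the point $a^{\prime }/m$ of the net $\frac{1}{m}\Z/\Z$, where $a^{\prime }:=\lfloor am/B\rfloor $. This is our analog of moving a chain onto the vertex set of a chassis in \cite{PW}. The map $a\mapsto a^{\prime }$ is additive only up to a bounded error, but that is enough.

\begin{lemma}
\label{net}There is a chain map $\rho :P(\Z)\rightarrow P(G)$ such that
\[
\rho \gen{1}=0,\qquad \rho \gen{B}=-m\gen{g},
\]
and the image of each basis element of degree at most $2n+2$ involves a bounded number of basis elements.
\end{lemma}

\begin{proof}
We construct a chain map $\widetilde{\rho }:P(\Z)\rightarrow P(\Z)$ and compose it with the map induced by $1\mapsto g$. In degree $1$ put
\[
\widetilde{\rho }\gen{a}:=\gen{a^{\prime }}-a^{\prime }\gen{1}-\gen{0}.
\]
Then $\pi \widetilde{\rho }=0$. Since $1^{\prime }=0$ and $B^{\prime }=m$, we get the stated values of $\rho $.

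Let $\sigma $ be a basis element of degree $2$. Then $\partial \sigma =\sum_{s}n_{s}\gen{a_{s}}$, where $\sum_{s}|n_{s}|$ is bounded and $\sum_{s}n_{s}a_{s}=0$. It follows that $|\sum_{s}n_{s}a_{s}^{\prime }|\leq \sum_{s}|n_{s}|$. Hence $\widetilde{\rho }(\partial \sigma )$ is a reduced cycle of bounded size, and we let $\widetilde{\rho }(\sigma )$ be a filling of bounded size, as provided by Lemma \ref{fill}. In higher degrees $\widetilde{\rho }(\partial \sigma )$ is a cycle, of bounded size in the relevant range by induction, and we continue in the same way.
\end{proof}

\begin{proposition}
\label{multiples}Every class in $N\cdot H_{2n+1}(G)$ is represented by a short cycle.
\end{proposition}

\begin{proof}
Let $B$ be the least power of $2$ greater than $m$, and let $x=jg\in G$. Apply Proposition \ref{fast} with $A_{0}=G$ and $A_{1}=\cdots =A_{n}=\Z$. Put
\[
c_{I}:=r_{I}\bigl(\gen{x}\otimes \gen{1}^{\otimes I}\bigr)\in P(G)\otimes P(\Z)^{\otimes I}.
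\]
This is a short chain of degree $2|I|+1$, and $c_{\emptyset }=\gen{x}$. The map $r$ is a natural chain map, and $r_{I\setminus i}$ does not act in slot $i$. Therefore
\begin{equation}
\partial c_{I}=\sum_{i\in I}\pm \bigl(c_{I\setminus i}\otimes \gen{B}_{i}-\mu _{B}^{(0)}c_{I\setminus i}\otimes \gen{1}_{i}\bigr),  \label{faces}
\end{equation}
where the subscript $i$ shows the slot. Let $\overline{P}$ be the based complex obtained from $P(\Z)$ by setting $\gen{1}$ and $\gen{B}$ to zero. By (\ref{faces}), the image $c$ of $c_{\{1,\dots ,n\}}$ in $P(G)\otimes \overline{P}^{\otimes n}$ is a cycle.

We next identify its class. Choose $y\in P_{2}(\Z)$ with $\partial y=\gen{B}-B\gen{1}$. The long exact sequence shows that the only non-zero homology group of $\overline{P}$ is $H_{2}\cong \Z$, generated by $y$. So $(\pi \otimes 1)c$ is homologous in $G\otimes \overline{P}^{\otimes n}$ to $x^{\prime }\otimes y^{\otimes n}$ for some $x^{\prime }\in G$. Let $\varphi :P_{1}(\Z)\rightarrow \Z$ be the coefficient of $\gen{B}$, and let $\omega :=\varphi \partial $. Then $\omega $ is a $2$-cocycle on $\overline{P}$ with $\omega (y)=1$. Fix $i\in I$, and apply to (\ref{faces}) the map that is $\pi $ in slot $0$, $\varphi $ in slot $i$, and $\omega $ in the other slots. Only the $i^{th}$ summand on the right survives, and we obtain
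\[
(\pi \otimes \omega ^{\otimes I})\,c_{I}=\pm (\pi \otimes \omega ^{\otimes (I\setminus i)})\,c_{I\setminus i}.
\]
By induction $x^{\prime }=\pm x$.

Modulo $m$, the map $\rho $ of Lemma \ref{net} vanishes on $\gen{1}$ and $\gen{B}$. So $1\otimes \rho ^{\otimes n}$ defines a chain map $G\otimes \overline{P}^{\otimes n}\rightarrow G\otimes P(G)^{\otimes n}$ to which Lemma \ref{absorb} applies. Let
\[
F:P(G)\otimes \overline{P}^{\otimes n}\rightarrow P(G)^{\otimes (n+1)}
\]
be the resulting bounded chain map. The chain $e:=-\rho (y)$ satisfies $\partial e=m\gen{g}$, and $(\pi \otimes 1)F(c)$ is homologous to $\pm x\otimes e^{\otimes n}$. Compare this with the cycle
\[
\tau :=\tfrac{1}{m}\,\partial (e^{\otimes (n+1)})=\sum_{i=0}^{n}e^{\otimes i}\otimes \gen{g}\otimes e^{\otimes (n-i)},
\]
for which $(\pi \otimes 1)\tau =g\otimes e^{\otimes n}$. Since $\pi \otimes 1$ is a quasi-isomorphism, $F(c)$ is homologous to $\pm j\tau $. Now $\Psi (\tau )=(n+1)\,\psi \gen{g}\,\psi (e)^{n}$ represents $N$ times a generator, by Lemma \ref{class}. So the short cycle $\Psi F(c)$ represents $\pm jN$ times this generator, and $j$ was arbitrary.
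\end{proof}

If $m$ is prime to $N$, this already gives every class. For the remaining primes we start with a mod $p$ cycle of bounded size and correct it by a short filling.

\begin{proposition}
\label{small}Suppose $m=p^{k}$, where $p$ is a prime dividing $N$. Then some generator of $H_{2n+1}(G)$ is represented by a short cycle.
\end{proposition}

\begin{proof}
Let $q$ be the least power of $p$ that does not divide $N$. Both $p$ and $q$ are bounded, so we may assume that $m\geq q$. Put $B:=m/q$ and $h:=Bg$, and let $H\cong \Z_{q}$ be the subgroup generated by $h$. Fix $e\in P_{2}(H)$ with $\partial e=q\gen{h}$, depending only on $q$. By Lemma \ref{class}, the cycle
\[
\xi :=(n+1)D\cdot n\,\psi \gen{h}\,\psi (e)^{n-1}\in C_{2n-1}(H)
\]
represents $N$ times a generator of $H_{2n-1}(H)$, which is a class of order $p$. We claim that $[g]\,\xi $ is the boundary of a short chain $u\in C_{2n+1}(G)$.

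Let $E$ be the complex of free $\Z[t]$-modules with a generator $x$ in degree $1$, a generator $\eta $ in degree $2$, and $\partial \eta =qtx$. Its $(n+1)^{st}$ tensor power over $\Z$ is a complex of free $\Z[t_{0},\dots ,t_{n}]$-modules. Write $x_{i},\eta _{i}$ for the generators in slot $i$, and reorder products with the usual signs. Consider
\[
\Theta :=\sum_{j\neq l}x_{j}\cdot t_{l}x_{l}\cdot \prod_{i\neq j,l}\eta _{i}\ \in \ E^{\otimes (n+1)}.
\]
This is a cycle, since the terms of $\partial \Theta $ containing $t_{l}x_{l}\cdot t_{i}x_{i}$ and $t_{i}x_{i}\cdot t_{l}x_{l}$ cancel. Let $K_{E}$ be the Koszul complex of the regular sequence $t_{1}-t_{0},\dots ,t_{n}-t_{0}$ on $E^{\otimes (n+1)}$. It maps quasi-isomorphically onto the quotient of $E^{\otimes (n+1)}$ in which all the $t_{i}$ are equal. In that quotient $\Theta $ is zero, because $x_{j}x_{l}=-x_{l}x_{j}$. Hence $\Theta $ is the boundary of an element $U\in K_{E}$ that depends only on $n$ and $q$.

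Since $\mu _{B}\gen{g}=\gen{h}$, the assignments $t^{a}x\mapsto \mu _{B}^{a}\gen{g}$ and $t^{a}\eta \mapsto \mu _{B}^{a}e$ define a bounded chain map $E\rightarrow P(G)$. It induces a chain map $K_{E}\rightarrow K(B)$, where all the $A_{i}$ are equal to $G$. Let $U_{G}$ and $\Theta _{G}$ be the images of $U$ and $\Theta $. Then $|U_{G}|$ is bounded, so $u:=\Psi r(U_{G})$ is short by Proposition \ref{fast}. As $r$ is the identity on $T$,
\[
\partial u=\Psi (\Theta _{G})=(n+1)n\,\psi \gen{g}\,\psi \gen{h}\,\psi (e)^{n-1}=[g]\,\xi .
\]
This proves the claim.

Choose $w\in C_{2n}(H)$ with $\partial w=p\xi $, depending only on $n$ and $q$. Then
\[
z:=[g]\,w+p\,u
\]
is a short cycle. The Bockstein of the mod $p$ cycle $w$ is the class of $\xi $, so $w$ is non-zero in $H_{2n}(H;\Z_{p})\cong \Z_{p}$. The class $\chi $ of $G$ restricts to the Chern class of a faithful character of $H$. It follows that $\chi ^{n}(w)\neq 0$ modulo $p$.

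Let $\alpha \in H^{1}(G;\Z_{p})$ be the homomorphism with $\alpha (g)=1$. The addition map $G\times H\rightarrow G$ pulls $\alpha \chi ^{n}$ back to $(\alpha _{1}+\alpha _{2})(\chi _{1}+\chi _{2})^{n}$, and only the term $\alpha _{1}\chi _{2}^{n}$ can be non-zero on $[g]\times w$. So modulo $p$,
\[
(\alpha \chi ^{n})(z)=(\alpha \chi ^{n})([g]\,w)=\pm \chi ^{n}(w)\neq 0.
\]
Thus the class of $z$ is not divisible by $p$, and it generates $H_{2n+1}(G)\cong \Z_{p^{k}}$.
\end{proof}

\medskip

\begin{proof}[Proof of Theorem \protect\ref{main}]
The group $H_{2n+1}(G)$ is the direct sum of the groups $H_{2n+1}(G_{p})$, where $G_{p}$ runs over the Sylow subgroups. For each prime $p$ dividing both $m$ and $N$, Proposition \ref{small} gives a short cycle $z_{p}$ generating $H_{2n+1}(G_{p})$. These cycles generate $H_{2n+1}(G)$ modulo $N$. So every class is the sum of a multiple of $N$ and the class of $\sum_{p}j_{p}z_{p}$, where $0\leq j_{p}<N$. By Proposition \ref{multiples} it has a short representative. Replacing $\varepsilon $ by $\frac{\varepsilon }{2}$ gives the theorem.
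\end{proof}

\section{The Chassis of a Cycle}

It remains to turn cycles into metrics. Let $\Gamma $ be a finitely presented group and $0\neq a\in H_{d}(\Gamma )$. A \textit{geometric cycle} representing $a$ is an oriented $d$-dimensional pseudomanifold $X$ with a map $f:X\rightarrow K(\Gamma ,1)$ such that $f_{\ast }[X]=a$. The systolic volume $\SV(\Gamma ,a)$ is the infimum of $\mathrm{vol}(X)/\mathrm{sys}_{f}(X)^{d}$ over all such cycles and all polyhedral metrics on them. Here $\mathrm{sys}_{f}$ is the least length of a loop whose image under $f$ is not contractible.

We need the following theorem of Babenko and Brunnbauer (\cite{Bru}; see also \cite{BB}, Theorem I). If $M$ is a closed oriented essential manifold of dimension $d\geq 3$ with fundamental group $\Gamma $, and $a\in H_{d}(\Gamma )$ is the image of its fundamental class, then
\begin{equation}
\SV(M)=\SV(\Gamma ,a).  \label{inv}
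\end{equation}
The next estimate is the easy half of Gromov's comparison between systolic volume and the number of simplices (\cite{G2}, 3.C).

\begin{proposition}
\label{chassis}If $d\geq 3$ and $a\neq 0$ is represented by a cycle $z\in C_{d}(\Gamma )$, then $\SV(\Gamma ,a)\leq C|z|$, where $C$ depends only on $d$.
\end{proposition}

\begin{proof}
The projection from the unnormalized bar complex to $C(\Gamma )$ has a natural section, which is a chain map. So $a$ is represented by a singular cycle in $K(\Gamma ,1)$ that is a signed sum of at most $C^{\prime }|z|$ simplices, with $C^{\prime }=C^{\prime }(d)$. Glue these simplices along pairs of cancelling faces and subdivide barycentrically twice. We obtain a finite union of oriented simplicial pseudomanifolds, mapped to $K(\Gamma ,1)$. If there is more than one, we take connected sums along $d$-simplices, after deforming the map to be constant on those simplices. The result is a geometric cycle $X$ representing $a$, with at most $((d+1)!)^{2}C^{\prime }|z|$ simplices of dimension $d$.

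Make each simplex regular with unit edges, so that it has volume at most $1$. The barycentric coordinates are $\sqrt{2}$-Lipschitz, and at each point one of them is at least $\frac{1}{d+1}$. A loop of length at most $\frac{1}{2(d+1)}$ therefore stays in the open star of a vertex and is contractible. Hence $\mathrm{sys}_{f}(X)\geq \frac{1}{2(d+1)}$.
\end{proof}

\medskip

\begin{proof}[Proof of Theorem \protect\ref{lens}]
The fundamental class of $L$ maps to a generator of $H_{2n+1}(\Z_{m})$. The upper bound follows from (\ref{inv}), Proposition \ref{chassis} and Theorem \ref{main}. The lower bound follows from (\ref{old}) for large $m$, and from Gromov's systolic inequality for the remaining values.
\end{proof}

\medskip

\begin{proof}[Proof of Corollary \protect\ref{sylow}]
By the transfer, the $p$-primary part of $H_{2n+1}(\Gamma )$ is the image of $H_{2n+1}(\Gamma _{p})$, where $\Gamma _{p}$ is a Sylow $p$-subgroup (\cite{Br}, III.10). By Theorem \ref{main}, every class is then represented by a cycle of size at most
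\[
C\sum_{p}(\log |\Gamma _{p}|)^{1+\varepsilon }\leq C(\log |\Gamma |)^{1+\varepsilon },
\]
and we conclude as before.

A spherical space form of odd dimension is orientable, and it is essential unless it is simply connected. The Sylow subgroups of its fundamental group are cyclic or generalized quaternion (\cite{Br}, VI.9). A generalized quaternion group has cohomological period $4$, so it cannot act freely on $S^{4j+1}$.
\end{proof}

\begin{remark}
The pseudomanifolds $X$ are not triangulations of lens spaces, and in general they could not be. Cha \cite{Cha} showed that the number of tetrahedra needed to triangulate $L(m,1)$ grows linearly with $m$. It is (\ref{inv}) that lets us replace the manifold by any cycle in the same homology class.
\end{remark}

\end{document}
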